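\documentclass{amsart}
\usepackage{amssymb}
\usepackage{mathrsfs}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bk}{\Bbbk}
\newcommand{\bO}{\mathbb{O}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\bbX}{\mathbb{X}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\fR}{\mathfrak{R}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\cO}{\mathscr{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\Diag}{\mathscr{D}}
\newcommand{\oDiag}{\overline{\mathscr{D}}}
\newcommand{\tR}{\widetilde{R}}
\newcommand{\oR}{\overline{R}}
\newcommand{\tB}{\widetilde{B}}
\newcommand{\hB}{\widehat{B}}
\newcommand{\Wf}{W_{\mathrm{f}}}
\newcommand{\fW}{{}^{\mathrm{f}} W}
\newcommand{\uv}{{\underline{v}}}
\newcommand{\uw}{{\underline{w}}}
\newcommand{\uH}{\underline{H}}
\newcommand{\ppn}{{}^\ell \hspace{-1pt} n}
\newcommand{\puH}{{}^\ell \hspace{-1pt} \underline{H}}
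\newcommand{\sT}{\mathsf{T}}
\newcommand{\ton}{\theta^{\mathrm{on}}}
\newcommand{\tout}{\theta^{\mathrm{out}}}
\newcommand{\Rep}{\mathrm{Rep}}
\newcommand{\Tilt}{\mathrm{Tilt}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\simto}{\xrightarrow{\sim}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sym}{Sym}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\title[Verma modules and characters of tilting modules]
{Verma modules in mixed characteristic and characters of tilting modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a short algebraic proof of the formula of Achar, Makisumi, Riche and
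Williamson which expresses the characters of indecomposable tilting modules of a
reductive group in characteristic $\ell>h$ through $\ell$-Kazhdan--Lusztig
polynomials. We deduce it from Soergel's description of deformed category
$\mathcal{O}$, carried out over a power series ring with $\ell$-adic coefficients.
Over this ring the prime $\ell$ plays the part of the imaginary root.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

\subsection{Overview}

Fix an algebraically closed field $\bk$ of characteristic $\ell$ and a connected
reductive $\bk$-group $\bG$ with simply-connected derived subgroup. Assume that
$\ell$ exceeds the Coxeter number $h$ of $\bG$. For a dominant weight $\lambda$,
write $\nabla(\lambda)$ for the induced module and $\sT(\lambda)$ for the
indecomposable tilting module of highest weight $\lambda$. Let $\Wf$ be the Weyl
group, $W$ the affine Weyl group with its $\ell$-dilated dot action, and
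$\fW \subset W$ the set of elements $w$ that are minimal in $\Wf w$. The purpose of
this paper is to give a short proof of the following theorem, in which $\ppn_{y,w}$
is the antispherical $\ell$-Kazhdan--Lusztig polynomial (see~\S\ref{ss:Hecke}).

\begin{thm}
\label{thm:main}
For all $y,w \in \fW$,
\[
\bigl( \sT(w \cdot 0) : \nabla(y \cdot 0) \bigr) = \ppn_{y,w}(1).
\]
\end{thm}

The formula was conjectured by Riche--Williamson~\cite{rw}. It is the main result
of Achar--Makisumi--Riche--Williamson~\cite[Theorem~7.6]{amrw}.

Our argument takes place among Verma modules for the Lie algebra of $\bG$, lifted to
characteristic $0$. On the side of representation theory it needs only classical
facts: the Harish-Chandra isomorphism, Verma's embedding theorem, the density of the
regular nilpotent Borel orbit, and the basic properties of translation functors. On
the side of the Hecke category, which defines $\ppn_{y,w}$, it needs the
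foundational theorems of Elias--Williamson and Abe. These make no reference to
representations of $\bG$, and are stated in Theorem~\ref{thm:Hecke}.

\subsection{Earlier proofs}

In~\cite{amrw} the formula is derived from a monoidal Koszul duality for Kac--Moody
groups, together with a chain of equivalences linking $\bG$-modules, coherent
sheaves on the Springer resolution, and mixed perverse sheaves on the affine
Grassmannian. We bypass that duality, and do not reprove it.

A second proof, by Riche--Williamson~\cite{rw-smith}, applies Smith--Treumann
theory to the Iwahori--Whittaker model of the geometric Satake equivalence. It
covers all blocks in all characteristics, which we do not attempt.

A third route is to make the Hecke category act on the principal block; it was shown
in~\cite{rw} that this implies the formula. Ciappara~\cite{ciappara} obtained such
an action from Smith--Treumann theory. Bezrukavnikov--Riche~\cite{br} obtained one
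from completed Harish-Chandra bimodules in characteristic $\ell$. They restrict
these to a Kostant section in the spectrum of the Frobenius center, split an Azumaya
algebra, and compare representations of the regular centralizer with Abe's
bimodules. Among the existing proofs theirs is the nearest to ours, and like them we
reach the Hecke category through Abe's theorem. However we use no sheaves, no
Frobenius center and no centralizer group scheme, and we do not construct a
categorical action.

\subsection{Soergel theory and quantum groups}

Our model is Soergel's description of category $\mathcal{O}$~\cite{soergel}. His
functor $\V$ is fully faithful on projective objects, and turns wall-crossing into
tensor product with a Bott--Samelson bimodule. Backelin~\cite{backelin}, building on
Kostant~\cite{kostant}, realized $\V$ as a Whittaker functor; see~\cite{ab} for the
compatibility of Whittaker functors with translation. After deformation, $\V$ is
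fully faithful on all modules with a Verma flag, as shown by Fiebig~\cite{fiebig}.
The method of checking such statements at primes of height one is familiar
from~\cite{ajs}.

For quantum groups at a root of unity, Losev~\cite{losev-quantum} uses Whittaker
coinvariants to embed the standardly filtered objects of a deformed category
$\mathcal{O}$ into bimodules over the completed affine Cartan. There the imaginary
direction comes from deforming the quantum parameter. This is the closest antecedent
of Section~\ref{sec:V}; see also the related work of Situ~\cite{situ}. The
equivariant modules that we use are lifts of objects of the modular category
$\mathcal{O}$ studied in~\cite{losev-modular}.

\subsection{The case of mixed characteristic}

The new ingredient here is the choice of the deformation ring. Let $\bO$ be the ring
of Witt vectors of $\bk$, let $\ft$ be the Cartan subalgebra over $\bO$, and let
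$R=\bO[\![\ft]\!]$. The Verma modules over $R$ with highest weights $w \cdot 0$,
$w \in W$, all have the same central character at the closed point, and have
distinct central characters at the generic point. Accordingly the \emph{affine} Weyl
group acts faithfully on $R$, with translations acting through multiples of $\ell$.
Soergel's arguments then produce Soergel bimodules for $W$, with the imaginary root
specialized to $-\ell$. We obtain functors
\[
\left\{ \begin{array}{c} \text{Hecke} \\ \text{category} \end{array} \right\}
\longrightarrow
\left\{ \begin{array}{c} \text{Bott--Samelson} \\ \text{$R$-bimodules} \end{array} \right\}
\xleftarrow[\sim]{\ \V\ }
\left\{ \begin{array}{c} \text{wall-crossings of} \\ \text{a Verma module} \end{array} \right\}
\longrightarrow
\left\{ \begin{array}{c} \text{tilting} \\ \text{modules} \end{array} \right\}.
\]
The first becomes fully faithful after extension of scalars to $R$. The last is
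induced by the map from a Verma module onto the trivial module. It is full for an
elementary reason: a map of representations can be tensored with the identity of the
Verma module. So the composition sends an indecomposable object to an indecomposable
module or to zero, and Theorem~\ref{thm:main} follows by comparing characters.

\subsection{Contents}

Section~\ref{sec:prelim} fixes notation, states the results that we quote, and
introduces Verma modules over $R$. In Section~\ref{sec:V} we prove that $\V$ is
fully faithful and compute its effect on translation functors. The functor from the
Hecke category to tilting modules is constructed in Section~\ref{sec:Diag-Tilt}, and
Theorem~\ref{thm:main} is deduced in Section~\ref{sec:application}.

\section{Preliminaries}
\label{sec:prelim}

Until Section~\ref{sec:application} we assume that $\bG$ is semisimple and simply
connected.

\subsection{Notation}
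\label{ss:notation}

The ring $\bO$ of Witt vectors of $\bk$ is a complete discrete valuation ring of
characteristic $0$, with uniformizer $\ell$ and residue field $\bk$. Unadorned
tensor products are over $\bO$, and a subscript denotes extension of scalars. Let
$G \supset B \supset T$ be a split form of $\bG$ over $\bO$, a Borel subgroup and a
split maximal torus. Write $\fg=\fn^- \oplus \ft \oplus \fn$ and
$\fb = \ft \oplus \fn$ for the Lie algebras of $G$ and $B$. Let $\bbX$ be the weight
lattice and $\fR$ the root system, the positive roots being those of $\fn$. Let
$\rho$ be their half-sum, and let $e_\alpha \in \fn$, $f_\alpha \in \fn^-$ be
Chevalley root vectors. We view coroots as elements of $\ft$. A \emph{lattice} is a
$G$-module which is free of finite rank over $\bO$.

The group $W=\Wf \ltimes \Z\fR$ acts on $\bbX$ by
$t_\gamma u \cdot \lambda = u(\lambda+\rho)-\rho+\ell\gamma$, and $W_\lambda$ denotes
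the stabilizer of $\lambda$. The set $S$ of Coxeter generators consists of the
$s_\alpha$ with $\alpha$ simple and the $t_\beta s_\beta$ with $\beta^\vee$ the
highest coroot of a component. An \emph{expression} is a finite sequence in $S$.

Since $\ell>h$, the prime $\ell$ is odd and very good. In particular
\begin{equation}
\label{eqn:lattices}
\ell\bbX \cap \Z\fR = \ell\Z\fR.
\end{equation}
Moreover $W_0=\{1\}$, and $y \mapsto y \cdot 0$ is a bijection from $\fW$ to the set
of dominant weights in $W \cdot 0$. For each $s \in S$ we can and do fix a weight
$\mu_s$ in the closure of the fundamental alcove with $W_{\mu_s}=\{1,s\}$;
see~\cite[\S\S II.6.2--6.3]{jantzen}.

Let $\psi : \fn^- \to \bO$ be the character with $\psi(f_\alpha)=1$ for all simple
$\alpha$. We also regard it as an element of $(\fg/\fb)^*$, and as an algebra
morphism $U(\fn^-) \to \bO$. We will use the following fact.
\begin{equation}
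\label{eqn:dense}
\begin{array}{c}
\text{If $K$ is an algebraically closed field over $\bO$,} \\
\text{the $B_K$-orbit of $\psi$ is dense in $(\fg/\fb)^*_K$.}
\end{array}
\end{equation}
Indeed, a nondegenerate invariant form identifies $(\fg/\fb)_K^*$ with $\fn_K$, and
$\psi$ with a sum $e$ of nonzero simple root vectors. In characteristic zero or very
good characteristic one has $[\fb_K,e]=\fn_K$, by~\cite[Proposition~2.2 and
Theorem~2.6]{springer}; see also~\cite[\S 3.1]{riche}.

\subsection{The Hecke category}
\label{ss:Hecke}

Let $\tR=\Sym(\ft \oplus \bO\delta)$, graded with generators in degree $2$. The
group $W$ acts faithfully on $\tR$: it fixes $\delta$, the subgroup $\Wf$ acts on
$\ft$ as usual, and $t_\gamma(x)=x-\la \gamma,x \ra \delta$ for $x \in \ft$. Set
\[
(a_s,a_s^\vee)=(\alpha^\vee,\alpha) \ \text{ if } s=s_\alpha, \qquad
(a_s,a_s^\vee)=(\delta-\beta^\vee,-\beta) \ \text{ if } s=t_\beta s_\beta.
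\]
Then $s(x)=x-\la a_s^\vee,x\ra a_s$, and these data form a realization of $(W,S)$
over $\bO$. For $w \in W$ we have
\begin{equation}
\label{eqn:roots}
w(a_s)=\pm(\gamma^\vee-n\delta) \quad \text{if} \quad wsw^{-1}=t_{n\gamma}s_\gamma
\quad (\gamma \in \fR,\ n \in \Z).
\end{equation}
Reduction modulo $(\ell,\delta)$ gives a realization over $\bk$ with polynomial ring
$\oR=\Sym(\ft_\bk)$, which is the one used in~\cite{rw} and~\cite[\S 7.1]{amrw}. Both
realizations come from a generalized Cartan matrix. Both are balanced, satisfy
Demazure surjectivity, and are faithful on finite parabolic subgroups. So the
results below apply to them; see~\cite[\S 5]{ew2} and~\cite[\S 2.1]{br} for these
conditions.

Let $\Diag$ and $\oDiag$ be the Karoubian envelopes of the additive hulls of the
corresponding Elias--Williamson categories. They have a grading shift $(1)$ and an
object $B_\uw$ for each expression $\uw=(s_1,\dots,s_n)$. We put
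$\Hom^\bullet(X,Y)=\bigoplus_i \Hom(X,Y(i))$, a module over the polynomial ring
acting on the left. Let $\cH$ be the Hecke algebra of $(W,S)$ over $\Z[v^{\pm1}]$,
with standard basis $(H_w)_{w \in W}$, and set
\[
\uH_\uw=(H_{s_1}+v)\cdots(H_{s_n}+v), \qquad
\tB_\uw=\tR \otimes_{\tR^{s_1}} \tR \otimes_{\tR^{s_2}} \cdots \otimes_{\tR^{s_n}} \tR(n).
\]

\begin{thm}[Elias--Williamson, Abe]
\label{thm:Hecke}
The following hold for $\Diag$ and $\tR$, and likewise for $\oDiag$ and $\oR$.
\begin{enumerate}
\item
\label{it:leaves}
$\Hom^\bullet(B_\uv,B_\uw)$ is free of finite rank over $\tR$, with the double leaves
as a basis.
\item
\label{it:categorification}
$\Diag$ is Krull--Schmidt. There is a $\Z[v^{\pm 1}]$-linear isomorphism $\ch$ from
its split Grothendieck group to $\cH$ with $\ch(B_\uw)=\uH_\uw$. Up to shift, the
indecomposable objects are objects $B_w$ indexed by $w \in W$, and
$\ch(B_w) \in H_w+\sum_{y<w}\Z[v^{\pm1}]H_y$.
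\item
\label{it:Abe}
There is a faithful $\tR$-linear monoidal functor from $\Diag$ to graded
$\tR$-bimodules sending $B_\uw$ to $\tB_\uw$. It is full if $W$ acts faithfully on
the polynomial ring (as it does for $\tR$, though not for $\oR$).
\end{enumerate}
\end{thm}

Parts~\eqref{it:leaves} and~\eqref{it:categorification} are proved
in~\cite[\S 6]{ew}. Part~\eqref{it:Abe} follows from~\cite{abe1}
and~\cite[Theorem~1.3]{abe2}, which identify $\Diag$ with a category of bimodules
carrying a generic decomposition indexed by $W$. When the action is faithful, every
bimodule map respects these decompositions.

Reducing the presentation modulo $(\ell,\delta)$ gives a functor $\Diag \to \oDiag$.
By~\eqref{it:leaves} it induces isomorphisms
\begin{equation}
\label{eqn:reduction}
\oR \otimes_{\tR} \Hom^\bullet_\Diag(B_\uv,B_\uw) \simto \Hom^\bullet_{\oDiag}(B_\uv,B_\uw).
\end{equation}
The functors in~\eqref{it:Abe} are compatible with this reduction. Indeed, they send
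dots and trivalent vertices to maps given by the same formulas in both cases, and a
$2m$-valent vertex to the unique bimodule map of degree $0$ preserving
$1 \otimes \cdots \otimes 1$.

By definition, $\puH_w$ is the character of the indecomposable object of $\oDiag$
indexed by $w$. Let $\mathrm{sgn}$ be the rank-one module for the Hecke algebra
$\cH_{\mathrm{f}}$ of $\Wf$ on which each $H_s$ acts by $-v$. The antispherical
module $\mathrm{sgn} \otimes_{\cH_{\mathrm{f}}} \cH$ has basis $N_y=1 \otimes H_y$
($y \in \fW$), and the polynomials $\ppn_{y,w}$ are defined by
\[
1 \otimes \puH_w=\sum_{y \in \fW} \ppn_{y,w} N_y \qquad (w \in \fW).
\]
By~\eqref{it:categorification}, $\ppn_{w,w}=1$, and $\ppn_{y,w}=0$ unless $y \leq w$.

\begin{lem}
\label{lem:local}
The object $B_w$ of $\Diag$ has character $\puH_w$, and the algebra
$\bk \otimes_{\tR} \End^\bullet(B_w)$ is local.
\end{lem}

\begin{proof}
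The functor $\Diag \to \oDiag$ preserves characters, since the classes of the shifts
of the $B_\uw$ span the Grothendieck group. By~\eqref{eqn:reduction}, the
endomorphism ring of the image of $B_w$ is a quotient of the local ring $\End(B_w)$.
So this image is indecomposable, and the leading term of its character shows that it
is the object indexed by $w$. Next, $\bk \otimes_{\tR} \End^\bullet(B_w)$ is a
finite-dimensional graded algebra whose degree-$0$ part is a nonzero quotient of
$\End(B_w)$, hence local. Such an algebra is local~\cite[Theorem~3.1]{gg}.
\end{proof}

\subsection{The center}
\label{ss:center}

Let $U=U(\fg)$ and $Z=U^G$. Denote by $z \mapsto z^\circ$ the Harish-Chandra
projection $Z \to \Sym(\ft)$, along $\fn^- U+U\fn$.

\begin{lem}
\label{lem:HC}
This map identifies $Z$ with the invariants in $\Sym(\ft)$ of the dot action of $\Wf$.
\end{lem}

\begin{proof}
After inverting $\ell$ this is Harish-Chandra's theorem. So it is enough to show
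that if $z \in Z$ and $\ell$ divides $z^\circ$, then $\ell$ divides $z$. Otherwise,
the symbol of the image of $z$ in $U_\bk$ is a nonzero $\bG$-invariant function on
$\fg_\bk^*$ which vanishes on $\ft_\bk^*$. But $\bG \cdot \ft^*_\bk$ is dense: the
action map $\bG \times \ft_\bk^* \to \fg_\bk^*$ has surjective differential at
$(1,\nu)$ whenever $\nu$ vanishes on no coroot.
\end{proof}

Let $R$ be the completion of $\tR/(\delta+\ell)=\Sym(\ft)$ at the maximal ideal
$(\ell,\ft)$. It is a power series ring over $\bO$, hence a unique factorization
domain. Let $Q$ be its fraction field. The group $W$ acts on $R$, with
$t_\gamma(x)=x+\ell\la\gamma,x\ra$ for $x \in \ft$. For $s \in S$, the reflection $s$
acts trivially on $R/a_sR$, and $2$ is invertible, so
\begin{equation}
\label{eqn:R-Rs}
R=R^s \oplus R^s a_s.
\end{equation}
The same holds for $\tR$.

Let $\xi : \ft \to R$ be the inclusion, viewed as an $R$-valued weight. For
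$\lambda \in \bbX$ define
\[
\chi_\lambda : Z \to R, \qquad \chi_\lambda(z)=z^\circ(\lambda+\xi),
\]
and let $\bar\chi_\lambda : Z \to \bk$ be its reduction. Checking separately for
translations and for elements of $\Wf$, we find that
\begin{equation}
\label{eqn:chi-w}
\chi_{w \cdot \lambda}=w \circ \chi_\lambda \qquad (w \in W).
\end{equation}

\begin{lem}
\label{lem:characters}
Let $\lambda,\nu \in \bbX$.
\begin{enumerate}
\item
\label{it:generic}
If $\chi_\lambda=\chi_\nu$, then $\lambda=\nu$.
\item
\label{it:special}
If $\lambda-\nu \in \Z\fR$, then $\bar\chi_\lambda=\bar\chi_\nu$ if and only if
$\nu \in W \cdot \lambda$.
\item
\label{it:completion}
The map $\chi_\lambda$ identifies the completion $\widehat{Z}_\lambda$ of $Z$ at
$\ker \bar\chi_\lambda$ with $R^{W_\lambda}$.
\end{enumerate}
\end{lem}

\begin{proof}
By Lemma~\ref{lem:HC}, two points of $\ft^*$ over a field give the same character of
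$Z$ exactly when they are conjugate under the dot action of $\Wf$. Over $Q$, the
equality $\nu+\xi=u \cdot (\lambda+\xi)$ forces $u=1$, which
gives~\eqref{it:generic}. Over $\bk$ we obtain~\eqref{it:special},
using~\eqref{eqn:lattices}.

The ring $\widehat{Z}_\lambda \otimes_Z \Sym(\ft)$ is the product of the completions
of $\Sym(\ft)$ at the points of the $\Wf$-orbit of $\lambda$ in $\ft_\bk^*$. Taking
invariants commutes with flat base change. Hence $\widehat{Z}_\lambda$ is the ring of
invariants of the stabilizer of this point in the completion at $\lambda$.
By~\eqref{eqn:lattices} that stabilizer is the image of $W_\lambda$ in $\Wf$. The
substitution $f \mapsto f(\lambda+\xi)$ identifies the completion with $R$, and the
action of the stabilizer with that of $W_\lambda$. This
proves~\eqref{it:completion}.
\end{proof}

\subsection{Deformed Verma modules}
\label{ss:Verma}

Let $A$ be a commutative $R$-algebra. Extend $\lambda \in \bbX$ and $\xi$ to $\fb$ by
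zero on $\fn$, and let $M_A(\lambda)$ be the $U_A$-module induced from the character
$\lambda+\xi : \fb \to A$. We denote its generator by $1$. The group $B$ acts on
$M_A(\lambda)$ through the adjoint action on $U$, twisted by $\lambda$.

An object of $\cO_A$ is a $U_A$-module $X$ with an $A$-linear algebraic action of
$B$ such that:
\begin{itemize}
\item
the map $U \otimes X \to X$ is $B$-equivariant, and the differential of the
$B$-action is $y \mapsto y-\xi(y)$;
\item
$X$ has a \emph{Verma flag}, that is, a finite filtration by $B$-stable submodules
whose subquotients are equivariantly isomorphic to modules $M_A(\nu)$,
$\nu \in \bbX$.
\end{itemize}
Morphisms in $\cO_A$ are \emph{all} $U_A$-linear maps. Objects of $\cO_A$ are free
over $U_A(\fn^-)$, and there are evident base change functors $X \mapsto X_A$ from
$\cO_R$ to $\cO_A$.

Morphisms in $\cO_R$ are automatically $B$-equivariant. Indeed they commute with the
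differential of the $B$-action, the modules have no $\ell$-torsion, and $B$ becomes
a connected group in characteristic $0$ once $\ell$ is inverted. In $\cO_\bk$, on the
other hand, we will use morphisms that are not equivariant. For instance
$M_\bk(\nu) \cong M_\bk(\nu+\ell\gamma)$ for $\gamma \in \bbX$.

The algebra $Z$ acts on $M_A(\nu)$ through $\chi_\nu$. Let
$I_\nu \subset Z \otimes R$ be the kernel of the induced map to $R$. If a Verma flag
of $X$ has weights $\nu_1,\dots,\nu_m$, then $Z \otimes R$ acts on $X$ through
$(Z \otimes R)/I_{\nu_1} \cdots I_{\nu_m}$. This is a finite $R$-algebra, so it is a
product of complete local rings, one for each distinct $\bar\chi_{\nu_i}$. Let
$\pr_\lambda X$ be the summand of $X$ belonging to $\bar\chi_\lambda$. It has a Verma
flag, formed by those $M_A(\nu_i)$ with $\bar\chi_{\nu_i}=\bar\chi_\lambda$. The
functor $\pr_\lambda$ commutes with base change.

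Let $\cO_A^\lambda \subset \cO_A$ be the full subcategory of objects having a Verma
flag with weights in $W \cdot \lambda$. For these objects the finite algebra above is
local, so the action of $Z$ extends to $\widehat{Z}_\lambda=R^{W_\lambda}$. We write
this action on the right. By~\eqref{eqn:chi-w},
\begin{equation}
\label{eqn:right-action}
m \cdot f=w(f)\, m \qquad \text{for } m \in M_A(w \cdot \lambda),\ f \in R^{W_\lambda}.
\end{equation}
On any finite collection of objects of $\cO_A^\lambda$, each $f \in R^{W_\lambda}$
acts as an element of $Z \otimes R$.

\begin{lem}
\label{lem:generic}
Every object of $\cO_Q$ is a direct sum of modules $M_Q(\nu)$.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:characters}\eqref{it:generic}, we can decompose under $Z$ and assume
that all weights in a Verma flag of $X$ are equal to $\nu$. Then $\fb$ acts by
$\nu+\xi$ on the $T$-weight space $X_\nu$. The resulting map
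$M_Q(\nu) \otimes_Q X_\nu \to X$ is an isomorphism, by induction on the length of the
flag.
\end{proof}

\subsection{Translation functors}
\label{ss:translation}

If $V$ is a lattice, then $V \otimes (-)$ preserves $\cO_A$. In fact, by the tensor
identity, a $B$-stable filtration of $V$ with rank-one subquotients gives a Verma
flag of $V \otimes M_A(\lambda)$. Its weights are the $\lambda+\nu$, with $\nu$
running over the weights of $V$.

For $s \in S$ let $V_s$ be the Weyl module over $\bO$ having $\mu_s$ as an extremal
weight. By Lemma~\ref{lem:characters}\eqref{it:special} we have functors
\[
\ton_s=\pr_{\mu_s}(V_s \otimes -) : \cO_A^0 \to \cO_A^{\mu_s}, \qquad
\tout_s=\pr_0(V_s^* \otimes -) : \cO_A^{\mu_s} \to \cO_A^0.
\]
They are exact and commute with base change, and $\tout_s$ is left adjoint to
$\ton_s$. We set $\Theta_s=\tout_s \ton_s$.

By~\cite[Lemma~II.7.7]{jantzen}, the only element of $W \cdot \mu_s$ obtained by
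adding a weight of $V_s$ to $w \cdot 0$ is $w \cdot \mu_s$. Similarly, the only
elements of $W \cdot 0$ obtained by adding a weight of $V_s^*$ to $w \cdot \mu_s$ are
$w \cdot 0$ and $ws \cdot 0$. The weights involved are extremal, so they have
multiplicity one. Hence
\begin{equation}
\label{eqn:translation-Verma}
\begin{array}{c}
\ton_s M_A(w \cdot 0) \cong M_A(w \cdot \mu_s), \\[2pt]
\text{$\tout_s M_A(w \cdot \mu_s)$ has a Verma flag with weights $w \cdot 0$, $ws \cdot 0$.}
\end{array}
\end{equation}

Let $\Rep_0(\bG)$ be the category of finite-dimensional $\bG$-modules whose
composition factors have highest weights in $W \cdot 0$, and let $\Tilt_0(\bG)$ be
its subcategory of tilting modules. Reading $\pr_\lambda$ as the generalized
$\bar\chi_\lambda$-eigenspace, the formulas above define the usual wall-crossing
functors $\Theta_s$ on $\Rep_0(\bG)$; see~\cite[\S II.7.6]{jantzen}. These preserve
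$\Tilt_0(\bG)$. Identify the Grothendieck group of $\Rep_0(\bG)$ with the
antispherical module at $v=1$, by $[\nabla(y \cdot 0)] \mapsto N_y$. Then $\Theta_s$
acts by right multiplication by $H_s+1$. For these facts
see~\cite[\S\S II.7.11--7.13 and II.E.11]{jantzen}. For $\uw=(s_1,\dots,s_n)$ we set
\[
P_\uw=\Theta_{s_n} \cdots \Theta_{s_1} M_R(0) \in \cO_R^0, \qquad
\sT_\uw=\Theta_{s_n} \cdots \Theta_{s_1}(\bk) \in \Tilt_0(\bG).
\]
Thus
\begin{equation}
\label{eqn:class-BS}
[\sT_\uw]=(1 \otimes \uH_\uw)|_{v=1}.
\end{equation}

\section{The functor \texorpdfstring{$\V$}{V}}
\label{sec:V}

In this section we describe the modules $P_\uw$, and the morphisms between them, in
terms of $R$-bimodules.

\subsection{Whittaker coinvariants}

For an $\fn^-$-module $X$ we set
\[
\V X=X \Big/ \sum_{y \in \fn^-} (y-\psi(y))X.
\]
On $\cO_A$ this is a functor to $Z \otimes A$-modules which commutes with base
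change. It is exact on short exact sequences of objects of $\cO_A$, because these
split over $U_A(\fn^-)$. The map $u \cdot 1 \mapsto \psi(u)$, $u \in U_A(\fn^-)$,
identifies $\V M_A(\lambda)$ with $A$. So $\V X$ is free over $A$, of rank the length
of a Verma flag of $X$.

If $X \in \cO_R^\lambda$, then $\V X$ is an $(R,R^{W_\lambda})$-bimodule.
By~\S\ref{ss:Verma}, the bimodule maps between two such modules are the same as the
$Z \otimes R$-linear maps.

\subsection{Full faithfulness}

Our first aim is the following version of Soergel's structure theorem.

\begin{thm}
\label{thm:V-ff}
For $X,X' \in \cO_R$, the functor $\V$ induces an isomorphism
\[
\Hom_{\cO_R}(X,X') \simto \Hom_{Z \otimes R}(\V X,\V X').
\]
\end{thm}

The proof rests on a lemma which treats all residue fields of $R$ at once.

\begin{lem}
\label{lem:faithful}
Let $K$ be a field over $R$, and let $f : X \to X'$ be a nonzero $B$-equivariant
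morphism in $\cO_K$. Then $\V f \neq 0$.
\end{lem}

\begin{proof}
We may assume that $K$ is algebraically closed. Choose Verma flags $(X_i)$ and
$(X'_j)$. Take $i$ minimal with $f(X_i) \neq 0$, and then $j$ minimal with
$f(X_i) \subset X'_j$. Then $f$ induces a nonzero equivariant map
$X_i/X_{i-1} \to X'_j/X'_{j-1}$. By exactness, $\V$ kills this map if it kills $f$.
So we may assume that $X=M_K(\lambda)$ and $X'=M_K(\lambda')$.

Write $f(1)=u \cdot 1$ with $u \in U_K(\fn^-)$. Then $u$ is nonzero, of weight
$\lambda-\lambda'=-\sum n_\alpha \alpha$, where the sum is over the simple roots. We
must show that $\psi(u) \neq 0$. Expand $u$ in a Poincar\'e--Birkhoff--Witt basis.
The only basis element of this weight not killed by $\psi$ is
$\prod f_\alpha^{n_\alpha}$, so $\psi(u)$ is the coefficient of this monomial.

The Poincar\'e--Birkhoff--Witt filtration of $M_K(\lambda')$ is $B$-stable, and its
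associated graded is $\Sym(\fg/\fb)_K$ twisted by $\lambda'$. Since $f(1)$ is a
$B$-eigenvector, the symbol $\sigma$ of $u$ is a nonzero $B$-semi-invariant function
on $(\fg/\fb)^*_K$. By~\eqref{eqn:dense}, $\sigma(\psi) \neq 0$. But $\sigma(\psi)$
is the coefficient of $\prod f_\alpha^{n_\alpha}$ in $\sigma$. Hence this monomial
occurs in $u$.
\end{proof}

\begin{proof}[Proof of Theorem~{\rm\ref{thm:V-ff}}]
The analogous map over $Q$ is bijective. This follows from Lemma~\ref{lem:generic},
since $\End(M_Q(\nu))=Q$ and the characters $\chi_\nu$ are distinct. As $X'$ is free
over $R$, our map is therefore injective.

Let $g : \V X \to \V X'$ be $Z \otimes R$-linear. Since $X$ is finitely generated
over $U_R$, there are a nonzero $a \in R$ and a morphism $f : X \to X'$ with
$\V f=ag$. Suppose that a prime element $\pi$ divides $a$, and let $K$ be the
fraction field of $R/\pi R$. Then $f_K$ is $B$-equivariant and $\V f_K=0$. By
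Lemma~\ref{lem:faithful} we have $f_K=0$, so that $f(X) \subset \pi X'$. We may then
replace $(f,a)$ by $(f/\pi,a/\pi)$. After finitely many steps $a$ is a unit.
\end{proof}

\subsection{Translation onto a wall}

Fix $s \in S$, and omit it from the notation $\mu_s$, $V_s$, $\ton_s$, $\tout_s$. Let
$v_-$ generate the lowest weight space of $V$. Since $\fn^- v_-=0$, the map
$m \mapsto \pr_\mu(v_- \otimes m)$ is $\fn^-$-linear. It induces a natural
transformation
\[
\eta_X : \V X \to \V \ton X \qquad (X \in \cO_A^0),
\]
which is compatible with base change.

\begin{prop}
\label{prop:on}
For $X \in \cO_R^0$, the map $\eta_X$ is an isomorphism of $(R,R^s)$-bimodules.
\end{prop}

\begin{proof}
Linearity for the right action can be checked over $Q$. By Lemma~\ref{lem:generic} it
is then enough to consider $M_Q(w \cdot 0)$. In this case $f \in R^s$ acts by $w(f)$
on both sides, by~\eqref{eqn:right-action} and~\eqref{eqn:translation-Verma}.

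To prove bijectivity we may assume, by exactness, that $X=M_R(\nu)$ with
$\nu \in W \cdot 0$. Both sides are then free of rank one, so it suffices to show
that $\eta$ is nonzero on $M_\bk(\nu)$. Let $\Sigma$ be the set of
$\nu \in W \cdot 0$ for which this holds. It is stable under translation by
$\ell\Z\fR$. We will show that it is nonempty and stable under $\Wf$.

Choose $u \in \Wf$ such that $u(\mu)$ is the lowest weight of $V$. The top quotient
in the Verma flag of $V \otimes M_\bk(u \cdot 0)$ is $M_\bk(u \cdot \mu)$. The
quotient map factors through $\pr_\mu$ and sends $v_- \otimes 1$ to $1$. Hence
$u \cdot 0 \in \Sigma$.

Now let $\nu \in W \cdot 0$, let $\alpha$ be a simple root, and choose $n \geq 0$
congruent to $\la \nu+\rho,\alpha^\vee \ra$ modulo $\ell$. The vector
$f_\alpha^n \cdot 1 \in M_\bk(\nu)$ is killed by $\fn$, and $\ft$ acts on it through
$s_\alpha \cdot \nu$. It therefore defines a morphism
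$j : M_\bk(s_\alpha \cdot \nu) \to M_\bk(\nu)$ in $\cO_\bk$. Since
$\psi(f_\alpha^n)=1$, the map $\V j$ is an isomorphism. Filter $V$ by
$\fn^-$-submodules with trivial rank-one subquotients. Verma modules being free over
$U_\bk(\fn^-)$, this filters $\V(\id_V \otimes j)$ with graded pieces $\V j$. So
$\V(\id_V \otimes j)$ is an isomorphism, and so is its direct summand $\V \ton j$. By
naturality of $\eta$, we have $\nu \in \Sigma$ if and only if
$s_\alpha \cdot \nu \in \Sigma$.
\end{proof}

\subsection{Translation out of a wall}

For $X \in \cO_R^\mu$, apply $\V$ to the unit $X \to \ton\tout X$ and compose with
$\eta_{\tout X}^{-1}$. This gives a natural morphism of $(R,R^s)$-bimodules
$\V X \to \V \tout X$, and hence a natural morphism of $R$-bimodules
\[
\zeta_X : \V X \otimes_{R^s} R \to \V \tout X.
\]

\begin{prop}
\label{prop:out}
For $X \in \cO_R^\mu$, the map $\zeta_X$ is an isomorphism.
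\end{prop}

We first check that a certain extension does not split.

\begin{lem}
\label{lem:nonsplit}
For $w \in W$, the module $\tout M_R(w \cdot \mu)$ is not isomorphic to
$M_R(w \cdot 0) \oplus M_R(ws \cdot 0)$.
\end{lem}

\begin{proof}
Write $wsw^{-1}=t_{n\gamma}s_\gamma$ with $\gamma$ positive.
By~\eqref{eqn:roots}, $w(a_s)=\pm(\gamma^\vee+n\ell)$ in $R$. Hence $R/w(a_s)R$ is a
power series ring over $\bO$, and its fraction field $K$ has characteristic $0$.

In $K$ we have $\la \xi,\gamma^\vee \ra=-n\ell$. So the highest weight
$\Lambda=w \cdot 0+\xi$ of $M_K(w \cdot 0)$ satisfies
\[
\la \Lambda+\rho,\gamma^\vee \ra \in \Z, \qquad
s_\gamma \cdot \Lambda=s_\gamma \cdot (w \cdot 0)+n\ell\gamma+\xi=ws \cdot 0+\xi.
\]
Verma's theorem~\cite[7.6.13]{dixmier} says that, in characteristic $0$, the Verma
module of highest weight $s_\gamma \cdot \Lambda$ embeds in that of highest weight
$\Lambda$ whenever $\la \Lambda+\rho,\gamma^\vee\ra \in \Z_{\geq 0}$. Thus one of the
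modules $M_K(w \cdot 0)$, $M_K(ws \cdot 0)$ embeds in the other. Call the target
$M$. Then
\[
\dim_K \Hom \bigl( M_K(w \cdot 0) \oplus M_K(ws \cdot 0), M \bigr) \geq 2.
\]
On the other hand, adjunction and~\eqref{eqn:translation-Verma} give
\[
\Hom(\tout M_K(w \cdot \mu),M) \cong \End(M_K(w \cdot \mu))=K. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~{\rm\ref{prop:out}}]
By exactness and~\eqref{eqn:R-Rs} we may assume that $X=M_R(w \cdot \mu)$. For
$y \in \{w,ws\}$ choose an isomorphism $\phi_y : X \to \ton M_R(y \cdot 0)$, and let
$c_y : \tout X \to M_R(y \cdot 0)$ correspond to it under adjunction. Then $\phi_y$
is the composition of the unit with $\ton c_y$. By naturality of $\eta$, the map
$m \mapsto \V c_y(\zeta_X(m \otimes 1))$ equals $\eta^{-1} \circ \V\phi_y$, so it is
an isomorphism.

Set $c=(c_w,c_{ws})$ and consider the maps of free left $R$-modules of rank $2$
\[
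\V X \otimes_{R^s} R \xrightarrow{\ \zeta_X\ } \V\tout X
\xrightarrow{\ \V c\ } \V M_R(w \cdot 0) \oplus \V M_R(ws \cdot 0).
\]
By the previous paragraph and~\eqref{eqn:right-action}, for suitable generators the
composition is $1 \otimes f \mapsto (w(f),ws(f))$. It sends the basis
$1 \otimes 1$, $1 \otimes a_s$ to $(1,1)$, $(w(a_s),-w(a_s))$. Its determinant is
therefore $-2w(a_s)$, which is a prime element of $R$. It follows that one of
$\zeta_X$ and $\V c$ is an isomorphism. If $\V c$ were an isomorphism, then so would
be $c$ by Theorem~\ref{thm:V-ff}, contradicting Lemma~\ref{lem:nonsplit}.
\end{proof}

Propositions~\ref{prop:on} and~\ref{prop:out} show that
$\V\Theta_s X \cong \V X \otimes_{R^s} R$ for $X \in \cO_R^0$. Since $\V M_R(0)$ is
the regular bimodule $R$, we obtain the following.

\begin{cor}
\label{cor:BS}
For any expression $\uw=(s_1,\dots,s_n)$, the $R$-bimodule $\V P_\uw$ is isomorphic to
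\[
\hB_\uw:=R \otimes_{R^{s_1}} R \otimes_{R^{s_2}} \cdots \otimes_{R^{s_n}} R.
\]
\end{cor}

\section{From diagrams to tilting modules}
\label{sec:Diag-Tilt}

\subsection{Statement}

This section is devoted to the following theorem.

\begin{thm}
\label{thm:Phi}
There is an additive functor $\Phi : \Diag \to \Tilt_0(\bG)$ with
$\Phi \circ (1)=\Phi$ and $\Phi(B_\uw)=\sT_\uw$, which for all $X,Y \in \Diag$
induces a surjection
\[
\bk \otimes_{\tR} \Hom^\bullet_\Diag(X,Y) \twoheadrightarrow \Hom_\bG(\Phi X,\Phi Y).
\]
\end{thm}

Section~\ref{sec:V} relates the bimodules $\hB_\uw$ to the modules $P_\uw$. It
remains to relate the former to $\Diag$, and the latter to tilting modules.

\subsection{Specializing the imaginary root}

By~\eqref{eqn:R-Rs}, the left modules $\tB_\uw$ and $\hB_\uw$ are both free on the
elements $1 \otimes a_{s_1}^{\epsilon_1} \otimes \cdots \otimes a_{s_n}^{\epsilon_n}$
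with $\epsilon_i \in \{0,1\}$. Hence $\hB_\uw=R \otimes_{\tR} \tB_\uw$. The right
action of $R$ on $\hB_\uw$ is continuous for the adic topology of the left module
structure. So a left $R$-linear map $\hB_\uv \to \hB_\uw$ is a bimodule map as soon
as it commutes with the right action of $\ft$. The functor of
Theorem~\ref{thm:Hecke}\eqref{it:Abe} thus gives maps
\[
\iota : R \otimes_{\tR} \Hom^\bullet_\Diag(B_\uv,B_\uw) \to
\Hom_{R\text{-}R}(\hB_\uv,\hB_\uw),
\]
compatible with composition.

\begin{prop}
\label{prop:specialization}
The map $\iota$ is an isomorphism.
\end{prop}

\begin{proof}
Put $H=\Hom^\bullet_\Diag(B_\uv,B_\uw)$, and let $E$ be the graded free $\tR$-module
of left $\tR$-linear maps $\tB_\uv \to \tB_\uw$. Let $x_1,\dots,x_r$ be a basis of
$\ft$, and let $d : E \to E(2)^{\oplus r}$ take commutators with the right actions of
the $x_i$. Since $\delta$ acts in the same way on both sides,
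Theorem~\ref{thm:Hecke}\eqref{it:Abe} identifies $H$ with $\ker d$. The target of
$\iota$ is the kernel of $R \otimes_{\tR} d$.

We first invert $\ell$. Multiplication by $\delta+\ell$ is injective on every graded
$\tR[1/\ell]$-module, as one sees from the component of lowest degree. Therefore
reduction modulo $\delta+\ell$ is exact on graded $\tR[1/\ell]$-modules. Since $R$ is
flat over $\tR/(\delta+\ell)$, we deduce that $\iota[1/\ell]$ is an isomorphism. As
$H$ is free, $\iota$ is injective.

Next we reduce modulo $\ell$. By~\eqref{eqn:reduction} and
Theorem~\ref{thm:Hecke}\eqref{it:Abe} for $\oDiag$, the map
$\oR \otimes_{\tR} H \to \oR \otimes_{\tR} E$ is injective. The ring $R/\ell R$ is a
completion of $\oR$, so it is flat over $\oR$. Hence
$R \otimes_{\tR} H \to R \otimes_{\tR} E$ is injective modulo $\ell$.

Finally let $g$ be a bimodule map, and write $\ell^n g=\iota(f)$ with $n \geq 0$
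minimal. If $n>0$, the previous paragraph shows that $\ell$ divides $f$, against
minimality. So $g=\iota(f)$.
\end{proof}

\subsection{Descent to \texorpdfstring{$\bG$}{G}-modules}

Let $R$ act on lattices through the map $R \to \bO$ which kills $\ft$. There is a
surjection of $U_R$-modules from $M_R(0)$ onto the trivial module $\bO$. For each
lattice $V$ it gives a surjection $q_V : V \otimes M_R(0) \to V$.

For $\uw=(s_1,\dots,s_n)$ set
$V_\uw=V_{s_n}^* \otimes V_{s_n} \otimes \cdots \otimes V_{s_1}^* \otimes V_{s_1}$.
By construction, $P_\uw$ is a direct summand of $V_\uw \otimes M_R(0)$, and $\sT_\uw$
is a direct summand of $\bk \otimes V_\uw$. A $U_R$-linear surjection respects the
decompositions according to the characters $\bar\chi_\lambda$. By induction on $n$,
the reduction of $q_{V_\uw}$ modulo $\ell$ therefore maps $P_\uw$ onto $\sT_\uw$.

\begin{prop}
\label{prop:descent}
Every morphism $P_\uv \to P_\uw$ induces a morphism of $\bG$-modules
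$\sT_\uv \to \sT_\uw$ on these quotients, and every morphism of $\bG$-modules
$\sT_\uv \to \sT_\uw$ arises in this way.
\end{prop}

\begin{proof}
Let $V,V'$ be lattices. A $U_R$-linear map $V \otimes M_R(0) \to V'$ is the same as a
vector of $V^* \otimes V'$ killed by $\fb$. In characteristic $0$ such a vector is
$G$-invariant. So every such map is of the form $\phi \circ q_V$ for a unique
$\phi \in \Hom_G(V,V')$. It follows that each morphism
$f : V \otimes M_R(0) \to V' \otimes M_R(0)$ descends to a unique
$\Gamma(f) \in \Hom_G(V,V')$. The assignment $\Gamma$ respects composition, and
$\Gamma(\phi \otimes \id)=\phi$.

Let $\epsilon_\uw$ be the idempotent of $V_\uw \otimes M_R(0)$ with image $P_\uw$, and
let $L_\uw$ be the image of $\Gamma(\epsilon_\uw)$. This is a direct summand of the
lattice $V_\uw$, equal to $q_{V_\uw}(P_\uw)$. Hence $\bk \otimes L_\uw=\sT_\uw$. The
map $\Gamma$ sends $\Hom(P_\uv,P_\uw)$ to $\Hom_G(L_\uv,L_\uw)$, which proves the
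first claim. It is onto $\Hom_G(L_\uv,L_\uw)$: extend $\phi : L_\uv \to L_\uw$ by zero
to $V_\uv$, and observe that $\phi=\Gamma(\epsilon_\uw(\phi \otimes \id)\epsilon_\uv)$.

It remains to lift morphisms $\sT_\uv \to \sT_\uw$ to morphisms $L_\uv \to L_\uw$.
Put $L=L_\uv^* \otimes L_\uw$. Since $\sT_\uv$ and $\sT_\uw$ are tilting,
\[
\mathsf{H}^1(G,L/\ell L)=\Ext^1_\bG(\sT_\uv,\sT_\uw)=0.
\]
So all the maps $(L/\ell^{i+1}L)^G \to (L/\ell^i L)^G$ are surjective. As $\bO$ is
complete and $\bO[G]$ is $\ell$-adically separated, the limit of this system is
$L^G$. Therefore $L^G \to (L/\ell L)^G$ is surjective.
\end{proof}

\begin{proof}[Proof of Theorem~{\rm\ref{thm:Phi}}]
For each expression fix an isomorphism $\V P_\uw \cong \hB_\uw$ as in
Corollary~\ref{cor:BS}. Proposition~\ref{prop:specialization},
Theorem~\ref{thm:V-ff} and Proposition~\ref{prop:descent} give maps
\[
R \otimes_{\tR} \Hom^\bullet_\Diag(B_\uv,B_\uw) \simto
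\Hom_{R\text{-}R}(\hB_\uv,\hB_\uw) \simto \Hom_{\cO_R}(P_\uv,P_\uw)
\twoheadrightarrow \Hom_\bG(\sT_\uv,\sT_\uw).
\]
They respect identities and composition. They are $R$-linear, where $R$ acts on the
last space through its residue field $\bk$. This defines $\Phi$ on the objects
$B_\uw(i)$ and proves surjectivity for them. Since $\Tilt_0(\bG)$ is closed under
direct sums and summands, both the functor and the surjectivity extend to $\Diag$.
\end{proof}

\section{The character formula}
\label{sec:application}

We return to the setting of the introduction.

\begin{proof}[Proof of Theorem~{\rm\ref{thm:main}}]
Restriction to the derived subgroup takes $\nabla(\lambda)$ and $\sT(\lambda)$ to the
corresponding modules for the restricted weight~\cite[\S\S II.2.10 and
II.E.7]{jantzen}. It is injective on the root lattice, and it does not change $W$ or
the polynomials $\ppn_{y,w}$. So we may assume that $\bG$ is semisimple and simply
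connected.

The maps $[X] \mapsto [\Phi X]$ and $[X] \mapsto (1 \otimes \ch(X))|_{v=1}$ are
additive on the split Grothendieck group of $\Diag$. By~\eqref{eqn:class-BS} they
agree on the classes $[B_\uw(i)]$, which span this group. So they are equal. By
Lemma~\ref{lem:local}, for $w \in \fW$ we obtain
\begin{equation}
\label{eqn:class-Bw}
[\Phi(B_w)]=\sum_{y \in \fW} \ppn_{y,w}(1) \, [\nabla(y \cdot 0)].
\end{equation}
In particular $\Phi(B_w) \neq 0$, since $\ppn_{w,w}=1$. By Theorem~\ref{thm:Phi},
the algebra $\End_\bG(\Phi(B_w))$ is a quotient of
$\bk \otimes_{\tR} \End^\bullet(B_w)$, which is local by Lemma~\ref{lem:local}. Hence
$\Phi(B_w)$ is an indecomposable tilting module, so that
$\Phi(B_w) \cong \sT(x \cdot 0)$ for some $x \in \fW$.

We show that $x=w$, by induction on the length of $w$. Since $\nabla(x \cdot 0)$
occurs in $\sT(x \cdot 0)$, formula~\eqref{eqn:class-Bw} gives $x \leq w$. Suppose
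that $x<w$. By induction $\Phi(B_x) \cong \sT(x \cdot 0) \cong \Phi(B_w)$. Comparing
the coefficients of $[\nabla(w \cdot 0)]$ then gives $0=\ppn_{w,x}(1)=\ppn_{w,w}(1)=1$,
which is absurd. Thus $\Phi(B_w) \cong \sT(w \cdot 0)$, and~\eqref{eqn:class-Bw} is
the formula to be proved.
\end{proof}

\end{document}
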